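\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\Ac{\mathcal{A}}
\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Gc{\mathcal{G}}
\def\Hc{\mathcal{H}}
\def\Ic{\mathcal{I}}
\def\Rc{\mathcal{R}}
\def\Vc{\mathcal{V}}
\def\eps{\varepsilon}
\def\dd{\mathsf{d}}
\def\dirac{\boldsymbol{\delta}}
\def\tr{\operatorname{tr}}
\def\out{^{\rm out}}
\allowdisplaybreaks

\begin{document}

\title{Optimal convergence rates in the randomization method\\
for partially observed path-dependent control problems}
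\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The randomization method represents the value of a partially observed, path-dependent control problem as the increasing limit of the solutions $Y^n$ to penalized backward SDEs. We study the speed of this convergence for bounded Lipschitz coefficients, without any non-degeneracy condition. Suppose that the intensity measure gives mass at least $c\,r^k$ to every ball of radius $r$ in the action space. Then the error is $O(n^{-1/(k+2)})$ under full observation, and also under partial observation if the action space is finite or the volatility is uncontrolled. Path-dependence costs at most a factor $\log n$, and the exponent is optimal. Every smaller exponent is reached for Markovian partially observed problems with smooth controlled volatility, and the exponent $1/(2k+2)$ is reached with no structural condition.

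The proof couples two controlled systems through a Gaussian reservoir. It also shows that controls which are constant on intervals of length $h$ approximate the value of a degenerate controlled diffusion within $O(h^{1/2})$. This order is optimal. It improves the order $1/6$ of Krylov and the order $1/4$ of Jakobsen, Picarelli and Reisinger.
\end{abstract}

\section{Introduction}

Bandini, Cosso, Fuhrman and Pham \cite{BCFP} proved that the value of a general control problem with partial observation is the limit of the solutions to a sequence of penalized backward stochastic differential equations (BSDEs). Our purpose is to find how fast this limit is approached.

A typical problem covered by their result is the following. A signal $\bar X$ and an observation $W$ obey
\begin{equation}\label{classical}
\begin{aligned}
d\bar X_t&=\bar b(\bar X_t,\alpha_t)\,dt+\bar\sigma^1(\bar X_t,\alpha_t)\,dV^1_t+\bar\sigma^2(\bar X_t,\alpha_t)\,dV^2_t,\\
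dW_t&=\bar h(\bar X_t,\alpha_t)\,dt+dV^2_t,
\end{aligned}
\end{equation}
where $V^1,V^2$ are independent Wiener processes. One maximizes the expectation of $\int_0^T\bar f(\bar X_t,\alpha_t)\,dt+\bar g(\bar X_T)$ over controls $\alpha$ adapted to $W$, with values in a set $A$. After a change of probability this is a special case of
\begin{equation}\label{state}
dX_t=b_t(X,\alpha_t)\,dt+\sigma_t(X,\alpha_t)\,dB_t,\qquad X_0=x_0,
\end{equation}
\begin{equation}\label{value}
\upsilon_0=\sup_\alpha J(\alpha),\qquad J(\alpha)=\E\Big[\int_0^Tf_t(X,\alpha_t)\,dt+g(X)\Big].
\end{equation}
Here $B=(V,W)$ is a Wiener process, $\alpha$ is adapted to $W$, and the coefficients may depend on the past of $X$.

The randomization method replaces $\alpha$ by the step process of a Poisson random measure with intensity $\lambda(da)\,dt$. One then optimizes over the changes of probability that turn this intensity into $\nu_t(a)\lambda(da)\,dt$. Under the restriction $\nu\le n$, the best reward is the initial value $Y^n_0$ of a BSDE with Lipschitz generator. The equivalence theorem of \cite{BCFP} says that
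\begin{equation}\label{qualitative}
Y_0^n\uparrow\upsilon_0\qquad\text{as }n\to\infty .
\end{equation}
The method goes back to \cite{Bou,KP,FP} and is surveyed in \cite{Fu}. The inequality $\upsilon_0\le\lim_nY_0^n$ is obtained in \cite{BCFP} by a density argument, and we know of no rate for \eqref{qualitative} in this literature. The closest estimates are those of Reisinger and Zhang \cite{RZ}, for Markovian impulse and switching problems in which interventions occur at Poisson times.

More is known about the related problem in which the control may change only at multiples of a time step $h$. For fully observed degenerate diffusions with bounded Lipschitz coefficients, Krylov \cite{Kr99} bounded the loss of value by $Ch^{1/6}$. This was used in \cite{KLP} to analyze a discretization of the constrained BSDE. Jakobsen, Picarelli and Reisinger \cite{JPR} improved the bound to $Ch^{1/4}$, which is to our knowledge the best one in that generality. The order $1/2$ is known for linear-convex problems \cite{RSTZ}. For path-dependent problems, Tan \cite{Tan} obtained the order $1/8$ for a probabilistic scheme, and Lauri\`ere and Talbi \cite{LT} the order $1/4$ in a mean field setting with uncontrolled volatility. Under partial observation, Li, Tan and Tang \cite{LTT} proved that a discrete scheme converges and left its rate open.

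We treat the two approximations together. Suppose that balls of radius $r$ in $A$ have $\lambda$-measure at least $c_0r^k$. Our main result, Theorem \ref{Main}, gives
\begin{equation}\label{rateintro}
0\le\upsilon_0-Y_0^n\le C\,n^{-1/(k+2)},
\end{equation}
with an extra factor $\log n$ in the path-dependent case. Under full observation no structure is required. Under partial observation the drift and the rewards are still arbitrary, but we restrict the way in which the control enters $\sigma$. Without this restriction we obtain the exponent $1/(2k+2)$. Our second result, Theorem \ref{Grid}, replaces $h^{1/4}$ by $h^{1/2}$ under the assumptions of \cite{JPR}. Proposition \ref{Lower} shows that the exponents $1/(k+2)$ and $1/2$ cannot be improved.

The bounds in \cite{Kr99,JPR} come from smoothing a value function. We use a coupling instead. The constrained controller simulates a nearly optimal unconstrained system, which we call the model. The noise that enters the true system is stored in a Gaussian reservoir, and the model draws its Brownian increments from it. The two states then differ by about the content of the reservoir, so the task is to keep its covariance matrix positive and small. With Poisson switching times we do this by a rule that leaves a Wishart law invariant. On a time grid we use Carath\'eodory's theorem.

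Several ingredients have antecedents. Completing a conditional variance by a Gaussian term is a classical device in martingale limit theorems, see \cite{Bol}. Balancing vectors by preserving a fixed law is the idea of \cite{LSS}, and our update resembles a hit-and-run step \cite{Smi}. Rounding by linear dependence is familiar from the Shapley--Folkman lemma and from \cite{BG}. We also use analogues of the queueing results of Burke \cite{Bur} and Little \cite{Lit}. All of these are proved below in the form that we need.

Section \ref{S:form} lists the assumptions and checks them for \eqref{classical}. Section \ref{S:rand} recalls the randomized problem and states the results. The two theorems are proved in Sections \ref{S:proof} and \ref{S:grid}. Section \ref{S:opt} contains the lower bounds and some numerical consequences. An estimate on waiting times, used in both proofs, is given in the Appendix.

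\section{General formulation and an application}\label{S:form}

\subsection{Notation and assumptions}

Fix $T>0$ and integers $q,d\ge1$, $m\ge0$. Let $\mathbf C_q$ be the space of continuous paths from $[0,T]$ to $\R^q$. Vectors and matrices carry the Euclidean norm, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. We treat two cases at once. For $x\in\mathbf C_q$ and $s\le t$ we set, in the \emph{Markovian case},
\[
|x|_t=|x(t)|,\qquad \dd_x(s,t)^2=t-s+|x(t)-x(s)|^2,
\]
and in the \emph{path-dependent case},
\[
|x|_t=\sup_{r\le t}|x(r)|,\qquad \dd_x(s,t)^2=t-s+\sup_{r,r'\in[s,t]}|x(r)-x(r')|^2 .
\]
Extended by symmetry, $\dd_x$ is a metric on $[0,T]$. For $z>1$ we put $\ell(z)=1$ in the Markovian case and $\ell(z)=\log z$ in the path-dependent case.

\medskip
\noindent{\bf (A1)}
\begin{itemize}
\item[(i)] $(A,\rho)$ is a compact metric space.
\item[(ii)] The maps $b,\sigma,f$ from $[0,T]\times\mathbf C_q\times A$ to $\R^q$, $\R^{q\times(m+d)}$, $\R$ are continuous in $a$ and bounded by a constant $L$. For $\psi=b,\sigma,f$,
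\[
|\psi_t(x,a)-\psi_t(x',a)|\le L|x-x'|_t,\qquad|\psi_t(x,a)-\psi_s(x,a)|\le L\,\dd_x(s,t).
\]
\item[(iii)] The map $g:\mathbf C_q\to\R$ satisfies $|g(x)-g(x')|\le Le^{L|x|_T+L|x'|_T}|x-x'|_T$.
\item[(iv)] The initial state $x_0$ has exponential moments of all orders.
\end{itemize}

\begin{Remark}
The Markovian case of {\bf (A1)} contains the setting of \cite{JPR}, and $\sigma$ may be degenerate. The assumption is stronger than what \cite{BCFP} needs for the qualitative statement \eqref{qualitative}. In particular the coefficients are bounded and depend only on the current action. A memory of the form $\int_0^t\varphi(\alpha_s)\,ds$ can be added to the state, but pointwise delays in the control are not covered.
\end{Remark}

\subsection{The partially observed control problem}

Let $B=(V,W)$ be a Wiener process in $\R^m\times\R^d$, independent of $x_0$. We write $\Ac^W$ for the set of $A$-valued processes that are progressive for the augmented filtration of $W$. The value $\upsilon_0$ is given by \eqref{state}--\eqref{value}, with the supremum taken over $\Ac^W$. Since $b$ and $\sigma$ are bounded, every exponential moment of $\sup_t|X_t|$ is bounded uniformly in the control. The problem is \emph{fully observed} if $m=0$ and $x_0$ is deterministic.

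For $h>0$, let $\Ac_h^W$ consist of the controls in $\Ac^W$ that are constant on each interval $[jh,(j+1)h)$, and put
\[
\upsilon_0^h=\sup_{\alpha\in\Ac^W_h}J(\alpha).
\]

\subsection{The classical problem with partial observation}\label{SS:classical}

Consider \eqref{classical} with bounded Lipschitz data. Under the reference probability, $(V^1,W)$ is a Wiener process. Take the state $X=(\bar X,X^2,X^3)$, where $X_0^2=X_0^3=0$ and
\[
d\bar X=(\bar b-\bar\sigma^2\bar h)\,dt+\bar\sigma^1dV^1+\bar\sigma^2dW,\qquad
dX^2=\bar h\cdot dW-\tfrac12|\bar h|^2dt,\qquad dX^3=\bar f\,dt .
\]
The physical probability has density $e^{X_T^2}$, so the reward is $\E[e^{X_T^2}(X_T^3+\bar g(\bar X_T))]$. Conditions {\bf (A1)}-(ii),(iii) hold. This example is the reason for allowing exponential growth in (iii).

\section{The randomized problem and its rate of convergence}\label{S:rand}

Let $\mathbf B(a,r)$ be the open ball in $A$. We fix $a_0\in A$ and a finite Borel measure $\lambda$ on $A$, and introduce the following condition.

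\medskip
\noindent{\bf (A2)}
\begin{itemize}
\item[(i)] $|\psi_t(x,a)-\psi_t(x,a')|\le L\rho(a,a')$ for $\psi=b,\sigma,f$.
\item[(ii)] There are $c_0>0$ and $k\ge0$ such that $\lambda(\mathbf B(a,r))\ge c_0r^k$ for all $a\in A$ and $0<r\le1$.
\end{itemize}

Part (ii) holds for Lebesgue measure on a convex body of $\R^k$. If $A$ is finite and $\lambda$ has full support, both parts hold with $k=0$, after enlarging $L$.

\subsection{The randomized problem and the penalized equation}

Let $\mu=\sum_{j\ge1}\dirac_{(S_j,\eta_j)}$ be a Poisson random measure on $(0,\infty)\times A$ with intensity $dt\,\lambda(da)$, independent of $(x_0,B)$. Set $I_t=\eta_j$ on $[S_j,S_{j+1})$, where $S_0=0$ and $\eta_0=a_0$, and let $X$ solve \eqref{state} with $I$ in place of $\alpha$. Let $\F^{W,\mu}$ be the augmented filtration of $(W,\mu)$. We denote by $\Vc_n$ the set of $\F^{W,\mu}$-predictable fields $\nu_t(a)$ with values in $(0,n]$. For $\nu\in\Vc_n$ put
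\begin{equation}\label{kappa}
\kappa_T^\nu=\exp\Big(\int_0^T\!\!\int_A(1-\nu_t(a))\,\lambda(da)\,dt\Big)\prod_{0<S_j\le T}\nu_{S_j}(\eta_j),\qquad d\P^\nu=\kappa_T^\nu\,d\P,
\end{equation}
and $J^\Rc(\nu)=\E^\nu[\int_0^Tf_t(X,I_t)\,dt+g(X)]$. Under $\P^\nu$, the compensator of $\mu$ is $\nu_t(a)\lambda(da)\,dt$ and $B$ is a Wiener process for the filtration of $(x_0,B,\mu)$.

Let $\hat g=\E[g(X)\mid\Fc_T^{W,\mu}]$ and let $\hat f$ be the $\F^{W,\mu}$-optional projection of $f_t(X,I_t)$. The penalized BSDE is
\[
Y_t^n=\hat g+\int_t^T\Big(\hat f_s+n\int_AU_s^n(a)^+\lambda(da)\Big)ds-\int_t^TZ_s^n\,dW_s-\int_t^T\!\!\int_AU_s^n(a)\,\mu(ds\,da).
\]
From \cite{BCFP} (Theorem 3.1 and the proof of Theorem 5.1) we use that this equation has a unique square integrable solution, and that
\begin{equation}\label{known}
Y_0^n=\sup_{\nu\in\Vc_n}J^\Rc(\nu)\le\upsilon_0 .
\end{equation}
This is proved there for $g$ of polynomial growth, and it extends to {\bf (A1)}-(iii) by truncating $g$. Indeed, the truncated rewards converge uniformly in $\alpha$ and $\nu$, and a Lipschitz BSDE is stable under $L^2$ convergence of its terminal condition.

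\subsection{Main results}

Let $C_b^{1,2}$ be the space of functions on $[0,T]\times\R^q$ that are bounded and continuous together with one time derivative and two space derivatives. Our structural condition is the following.

\medskip
\noindent{\bf (A3)} At least one of the following holds.
\begin{itemize}
\item[(a)] The problem is fully observed.
\item[(b)] There is a finite Borel partition of $A$ such that every $\sigma_t(x,\cdot)$ is constant on each piece. This is the case if $A$ is finite or if $\sigma$ is uncontrolled.
\item[(c)] The problem is Markovian and $\sigma_t(x,a)=\sum_l\Gamma^l(t,x(t))\varphi^l(a)$ is a finite sum, with $\Gamma^l\in C_b^{1,2}$ and $\varphi^l:A\to\R$ bounded and Borel.
\end{itemize}

\begin{Theorem}\label{Main}
Assume {\bf (A1)} and {\bf (A2)}. The following bounds hold for all $n\ge2$, with constants independent of $n$.
\begin{itemize}
\item[\rm(i)] Under {\bf (A3)},
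\[
0\le\upsilon_0-Y_0^n\le C\,\ell(n)\,n^{-1/(k+2)} .
\]
\item[\rm(ii)] Suppose that the problem is Markovian, that $A\subset\R^{k'}$, and that $\sigma_t(x,a)=\Gamma(t,x(t),a)$ with $\Gamma$ infinitely differentiable in $a\in\R^{k'}$. Suppose that, for every multi-index $\beta$, $\partial_a^\beta\Gamma(\cdot,\cdot,a)$ is bounded in $C_b^{1,2}$ locally uniformly in $a$. Then $0\le\upsilon_0-Y_0^n\le C_\varkappa n^{-\varkappa}$ for every $\varkappa<1/(k+2)$.
\item[\rm(iii)] In all cases, $0\le\upsilon_0-Y_0^n\le C\,\ell(n)\,n^{-1/(2k+2)}$.
\end{itemize}
\end{Theorem}

For the problem of Section \ref{SS:classical}, part (i) applies if $A$ is finite. It also applies if $\bar\sigma^1,\bar\sigma^2,\bar h$ are uncontrolled, or polynomial in the control with $C_b^2$ coefficients. Part (ii) applies if these three functions are smooth with bounded derivatives.

\begin{Theorem}\label{Grid}
Assume {\bf (A1)}. If the problem is fully observed, or if $A$ is finite, then
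\[
0\le\upsilon_0-\upsilon_0^h\le C\,\ell(1/h)\,h^{1/2},\qquad0<h\le1/2 .
\]
\end{Theorem}

\begin{Proposition}\label{Lower}
For every integer $k\ge0$ there is a Markovian problem satisfying {\bf (A1)}, {\bf (A2)} and all three conditions in {\bf (A3)} for which $\upsilon_0-Y_0^n\ge c\,n^{-1/(k+2)}$ for all $n\ge1$, with $c>0$. For $k\ge1$ the same problem satisfies $\upsilon_0-\upsilon_0^h\ge c\,h^{1/2}$ for $0<h\le1/2$.
\end{Proposition}

\begin{Remark}
We have not been able to remove {\bf (A3)} from Theorem \ref{Main}-(i). Under partial observation, with $k\ge1$ and a controlled volatility that is only Lipschitz, our results place the best exponent between $1/(2k+2)$ and $1/(k+2)$. We also do not claim that the logarithmic factor is optimal.
\end{Remark}

\section{Proof of Theorem \ref{Main}}\label{S:proof}

The lower bound $0$ is \eqref{known}. The upper bounds are obtained in three stages.
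\begin{itemize}
\item We replace a given control by a model on a very fine grid. A \emph{schedule} tells the true controller which action of the model to play, and for how long. The Brownian motion of the model is built from the true one (Lemma \ref{L:res}).
\item We bound the difference of the rewards in terms of the size of the schedule (Proposition \ref{P:comp} and Lemma \ref{L:noise}).
\item We construct a small schedule that switches only at Poisson times (Lemma \ref{L:stat}), and realize it with an intensity bounded by $n$ (Lemma \ref{L:adm}).
\end{itemize}
The first two stages will also serve for Theorem \ref{Grid}. Unless stated otherwise, $C$ depends only on $L,T,q,m,d$ and the law of $x_0$.

We use two standard estimates. Let $\Xi$ be an It\^o process with coefficients bounded by $L$, and let $S\le S'$ be stopping times. The Burkholder--Davis--Gundy inequality, whose constant is of order $\sqrt p$ for continuous martingales \cite{BY}, gives
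\begin{equation}\label{bdg}
\Big\|\sup_{S\le t\le S'}|\Xi_t-\Xi_S|\Big\|_p\le L\|S'-S\|_p+C\sqrt p\,\big\|\sqrt{S'-S}\big\|_p,\qquad p\ge2 .
\end{equation}
Next, if random variables $\Xi_1,\dots,\Xi_M$ satisfy $\|\Xi_j\|_p\le pz$ for all integers $p\ge2$, then
\begin{equation}\label{max}
\big\|\max_j|\Xi_j|\big\|_2\le Cz\log(eM).
\end{equation}
To see this, bound the left side by $M^{1/p}pz$ and take $p=\lceil2\log(eM)\rceil$.

\subsection{Reduction to a discrete model}

By adding $\int_0^tf_s\,ds$ to the state and enlarging $L$, we may assume that $f=0$. This adds a zero row to $\sigma$ and preserves all the assumptions.

Let $N\ge1$, $\eps=T/N$ and $u_i=i\eps$. A \emph{policy} $\mathsf a$ is a family of Borel maps $\mathsf a_i:C([0,u_i];\R^d)\to A$, $0\le i<N$. Given a Wiener process $\tilde B=(\tilde V,\tilde W)$ independent of $x_0$, the \emph{model} is defined by $\tilde X_0=x_0$ and
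\begin{gather*}
\alpha_i=\mathsf a_i(\tilde W|_{[0,u_i]}),\qquad b_i=b_{u_i}(\tilde X,\alpha_i),\qquad\sigma_i=\sigma_{u_i}(\tilde X,\alpha_i),\\
\tilde X_u=\tilde X_{u_i}+b_i(u-u_i)+\sigma_i(\tilde B_u-\tilde B_{u_i}),\qquad u\in[u_i,u_{i+1}].
\end{gather*}
We write $\tilde J(\mathsf a)=\E\,g(\tilde X)$ and $\dd=\dd_{\tilde X}$.

Every $\alpha\in\Ac^W$ is a limit of step controls on these grids, for the distance $\E\int_0^T\rho(\alpha_t,\alpha_t')\,dt$ (\cite[Lemma 3.2.6]{Kr80}). By dominated convergence and Gronwall's lemma, the corresponding models converge in $L^2$, uniformly in time, to the solution of \eqref{state}. Hence
\begin{equation}\label{reduction}
\upsilon_0\le\limsup_{N\to\infty}\ \sup_{\mathsf a}\tilde J(\mathsf a).
\end{equation}
From now on we fix a policy with $\eps$ small. All bounds will be uniform in $\eps$ and $\mathsf a$.

\subsection{The Gaussian reservoir}

Let $\phi_i\in\R^D$, $0\le i<N$, be unit vectors such that $\phi_i$ is a Borel function of $\tilde W|_{[0,u_i]}$. They will be chosen later to describe how $\sigma_i$ depends on the control.

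\begin{Definition}
A \emph{schedule} consists of
\begin{itemize}
\item a random element $\Ec$;
\item a time $\tau_0\ge0$ and a positive definite $D\times D$ matrix $Q_0$, which are Borel functions of $\Ec$;
\item durations $\xi_i\ge0$ and indices $j_i\in\{0,\dots,i\}$, for $0\le i<N$, which are Borel functions of $(\Ec,\tilde W|_{[0,u_i]})$.
\end{itemize}
We set
\[
\tau_{i+1}=\tau_i+\xi_i,\qquad Q_i'=Q_i+\xi_i\phi_{j_i}\phi_{j_i}^\top,\qquad Q_{i+1}=Q_i'-\eps\phi_i\phi_i^\top,
\]
and we require that every $Q_i$ be positive definite, whatever the path $\tilde W$.
\end{Definition}

The true controller will play the action $\alpha_{j_i}$, or one close to it, on $[\tau_i,\tau_{i+1})$. The model then advances by one step. Most of these intervals will be empty.

Given a schedule, we now construct $\tilde B$. Take the following independent objects: $x_0$, $\Ec$, a Wiener process $B=(V,W)$ on $[0,\infty)$, a standard Gaussian $D\times(m+d)$ matrix $\mathsf G$, standard Gaussian vectors $\zeta_i\in\R^{m+d}$, and Brownian bridges $\beta_i$ in $\R^{m+d}$ on $[0,\eps]$. Put $G_0=Q_0^{1/2}\mathsf G$, $\tilde B_0=0$ and $\Delta_iB=B_{\tau_{i+1}}-B_{\tau_i}$, and define recursively
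\begin{equation}\label{recursion}
\begin{aligned}
G_i'&=G_i+\phi_{j_i}(\Delta_iB)^\top,\\
\Delta_i\tilde B&=\eps\,(G_i')^\top(Q_i')^{-1}\phi_i+\big(\eps-\eps^2\phi_i^\top(Q_i')^{-1}\phi_i\big)^{1/2}\zeta_i,\\
G_{i+1}&=G_i'-\phi_i(\Delta_i\tilde B)^\top,\\
\tilde B_{u_i+s}&=\tilde B_{u_i}+(s/\eps)\Delta_i\tilde B+\beta_i(s),\qquad0\le s\le\eps .
\end{aligned}
\end{equation}
The square root is real because $Q_i'-\eps\phi_i\phi_i^\top$ is positive definite. The matrix $G_i$ is the reservoir. We also set
\[
Z_i=G_i-Q_i(Q_i')^{-1}G_i',\qquad\Gc_i=\sigma\big(x_0,\Ec,\tilde B|_{[0,u_i]},Z_0,\dots,Z_{i-1}\big).
\]
Note that $\xi_i$, $j_i$, $Q_i'$ and $Q_{i+1}$ are $\Gc_i$-measurable.

\begin{Lemma}\label{L:res}
Conditionally on $\Gc_i$, the columns of $G_i$ are independent with law $N(0,Q_i)$, the columns of $Z_i$ have law $N(0,Q_i-Q_i(Q_i')^{-1}Q_i)$, and $(\tilde B_{u_i+s}-\tilde B_{u_i})_{s\le\eps}$ is a Wiener process independent of $Z_i$. In particular, $\tilde B$ is a Wiener process independent of $(x_0,\Ec)$.
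\end{Lemma}

\begin{proof}
The assertion on $G_0$ is clear. Assume the assertion on $G_i$. The time $\tau_i$ is a stopping time for the filtration of $B$ initially enlarged by $x_0$, $\Ec$, $\mathsf G$ and $(\zeta_j,\beta_j)_{j<i}$. Let $\Hc_i$ be the corresponding $\sigma$-algebra at time $\tau_i$. It contains $\Gc_i\vee\sigma(G_i)$. By the strong Markov property, $\Delta_iB$, $\zeta_i$, $\beta_i$ are independent given $\Hc_i$, and $\Delta_iB$ has conditional law $N(0,\xi_i\mathrm{Id})$. Since $\xi_i$ is $\Gc_i$-measurable, $G_i$, $\Delta_iB$, $\zeta_i$, $\beta_i$ are independent centered Gaussians given $\Gc_i$.

The recursion treats the $m+d$ coordinates of the noise separately. We therefore compute with a single one, conditionally on $\Gc_i$. The vector $G_i'$ has covariance $Q_i'$, and $\mathrm{Cov}(G_i,G_i')=Q_i$. Thus $Z_i$ has the stated covariance and is independent of $(G_i',\zeta_i,\beta_i)$. By \eqref{recursion}, $\mathrm{Var}(\Delta_i\tilde B)=\eps$ and $\mathrm{Cov}(G_i',\Delta_i\tilde B)=\eps\phi_i$. Hence $G_{i+1}$ is independent of $\Delta_i\tilde B$ and has covariance $Q_{i+1}$. So $Z_i$, $\Delta_i\tilde B$, $\beta_i$, $G_{i+1}$ are conditionally independent. This gives the remaining assertions at step $i$ and the assertion on $G_{i+1}$.
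\end{proof}

Let $\F$ be the augmented filtration of $B$, initially enlarged by all the other independent objects. The $\tau_i$ are $\F$-stopping times, and $\tilde B|_{[0,u_i]}$ is $\Fc_{\tau_i}$-measurable. Let $\Theta$ collect the last $d$ columns of $\mathsf G$ and the last $d$ coordinates of all $\zeta_i$ and $\beta_i$. Because \eqref{recursion} does not mix coordinates,
\begin{equation}\label{observable}
\tilde W|_{[0,u_i]}\text{ is a Borel function of }\Theta,\ \Ec\text{ and }W_{\cdot\wedge\tau_i}.
\end{equation}
The controller can therefore follow the schedule without observing $V$ or $x_0$.

We say that the schedule has \emph{size} $\theta$ if $\eps\le\theta\le1/3$ and
\begin{equation}\label{size}
\|\tau_0\|_p+\|\tr Q_i\|_p\le p\,\theta\qquad\text{for all $i$ and all integers }p\ge1 .
\end{equation}
We then write $\ell=\ell(1/\theta)\ge1$. Since the $\phi_i$ are unit vectors, $\tau_i-u_i=\tau_0+\tr Q_i-\tr Q_0$. Hence
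\begin{equation}\label{lag}
\|\tau_i-u\|_p\le3p\,\theta\qquad\text{whenever }|u-u_i|\le\eps .
\end{equation}

\subsection{Comparison of the two systems}

Define $R_i=R_i^b+R_i^\sigma$, for $0\le i\le N$, by
\[
R_i^b=\sum_{l<i}(\xi_lb_{j_l}-\eps b_l),\qquad R_i^\sigma=\sum_{l<i}(\sigma_{j_l}\Delta_lB-\sigma_l\Delta_l\tilde B).
\]
We measure such sequences by the seminorm
\[
[R]=\max_{\Ic}\big\|\max_{i\in\Ic}|R_i|\big\|_2 .
\]
Here $\Ic$ ranges over the deterministic subsets of $\{0,\dots,N\}$ with one element in the Markovian case, and with at most $1+T/\theta$ elements in the path-dependent case. Clearly $[R]\le\|\max_i|R_i|\|_2$. By \eqref{max}, if $\|R_i\|_p\le pz$ for all $i$ and all integers $p\ge2$, then $[R]\le C\ell z$.

\begin{Proposition}\label{P:comp}
Consider a schedule of size $\theta$. Let $I$ be an $\F$-progressive $A$-valued process with $\rho(I_t,\alpha_{j_i})\le\delta$ for $t\in[\tau_i,\tau_{i+1})$ and $0\le i<N$. If $\delta>0$, assume {\bf (A2)}{\rm-(i)}. Let $X$ solve \eqref{state} with control $I$. Then
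\[
|\E\,g(X)-\tilde J(\mathsf a)|\le C\big(\ell\sqrt\theta+\delta+[R]+w\big),\qquad\text{where }w^2=\E\sum_{i<N}\xi_i\,\dd(u_{j_i},u_i)^2 .
\]
\end{Proposition}

\begin{proof}
{\bf Step 1.} Let $\hat X$ be the $\F$-It\^o process driven by $B$ that starts at $x_0$, has coefficients $(b_{j_i},\sigma_{j_i})$ on $[\tau_i,\tau_{i+1})$, and has zero coefficients outside $[\tau_0,\tau_N)$. Then $\hat X_{\tau_i}-\tilde X_{u_i}=R_i$. Let $t\le T$ and $i=\lfloor t/\eps\rfloor$. Apply \eqref{bdg} to $\hat X$ and to $\tilde X$, each in its own filtration, and use \eqref{lag}. This gives
\[
\Big\|\sup_{t\le s\le(t+\theta)\wedge T}|\hat X_s-\tilde X_s-R_i|\Big\|_p\le Cp\sqrt\theta .
\]
In the Markovian case take $p=2$. In the path-dependent case let $t$ run through the multiples of $\theta$ and use \eqref{max}. In both cases
\begin{equation}\label{step1}
\sup_{t\le T}\E|\hat X-\tilde X|_t^2\le C(\ell^2\theta+[R]^2).
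\end{equation}

{\bf Step 2.} Let $U_t=\min\{u_i:i<N,\ \tau_{i+1}>t\}$, with $\min\emptyset=T$. Thus $U_t=u_i$ on $[\tau_i,\tau_{i+1})$. For $u\in[u_i,u_{i+1})$ we have $\{U_t\le u\}=\{\tau_{i+1}>t\}$. So $U_t$ is a stopping time for the filtration of $\tilde B$ initially enlarged by $(x_0,\Ec)$, and \eqref{bdg} gives $\E\,\dd(t,U_t)^2\le C\,\E|t-U_t|$. Moreover,
\[
\int_0^T|t-U_t|\,dt=\int_0^T\!\!\int_0^T|1_{\{t\le u\}}-1_{\{U_t\le u\}}|\,dt\,du\le\sum_{i<N}\int_{u_i}^{u_{i+1}}|\tau_{i+1}-u|\,du .
\]
By \eqref{lag},
\begin{equation}\label{step2}
\E\int_0^T\dd(t,U_t)^2\,dt\le C\theta .
\end{equation}

{\bf Step 3.} For $t\in[\tau_i,\tau_{i+1})\cap[0,T]$,
\[
|\sigma_t(X,I_t)-\sigma_{j_i}|\le L\big(\delta+|X-\hat X|_t+|\hat X-\tilde X|_t+\dd(t,U_t)+\dd(u_{j_i},u_i)\big),
\]
and the same holds for $b$. The set $[0,T]\setminus[\tau_0,\tau_N)$ has expected length at most $4\theta$, and on it the coefficients of $X$ and $\hat X$ differ by at most $L$. Both $X$ and $\hat X$ are $\F$-It\^o processes. Doob's inequality, \eqref{step1} and \eqref{step2} therefore yield
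\[
\E|X-\hat X|_t^2\le C\int_0^t\E|X-\hat X|_s^2\,ds+C(\ell^2\theta+\delta^2+[R]^2+w^2).
\]
By Gronwall's lemma and \eqref{step1}, $\E|X-\tilde X|_T^2\le C(\ell^2\theta+\delta^2+[R]^2+w^2)$. Lemma \ref{L:res} shows that $\E\,g(\tilde X)=\tilde J(\mathsf a)$. We conclude by {\bf (A1)}-(iii), the Cauchy--Schwarz inequality and the exponential moments of $X$ and $\tilde X$.
\end{proof}

\subsection{Estimate of the noise term}

Suppose that
\begin{equation}\label{factor}
\sigma_i=\sum_{l=1}^DH_i^l\phi_i^l+\hat\sigma_i,\qquad|\hat\sigma_i|\le r,
\end{equation}
for matrices $H_i^l$ and a constant $r$. Unlike $\phi_i$, the $H_i^l$ need not be observable. Let $\mathbf e_1,\dots,\mathbf e_D$ be the canonical basis of $\R^D$.

\begin{Lemma}\label{L:noise}
Consider a schedule of size $\theta$.
\begin{itemize}
\item[\rm(a)] If $r=0$ and $H_i^l=H^l$ is a constant, then $[R^\sigma]\le C(\sum_l|H^l|^2)^{1/2}\ell\sqrt\theta$.
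\item[\rm(b)] Suppose that $j_i=i$, that $Q_0$ is diagonal, that $\phi_i\in\{\mathbf e_1,\dots,\mathbf e_D\}$, and that $H_i^l=\sigma_{u_i}(\tilde X,a^l)$ for fixed $a^1,\dots,a^D\in A$. Then $[R^\sigma]\le C(\ell\sqrt\theta+r)$.
\item[\rm(c)] In the Markovian case, suppose that $j_i=i$ and $H_i^l=\Gamma^l(u_i,\tilde X_{u_i})$. Put $\Lambda^2=\sum_l\|\Gamma^l\|^2_{C_b^{1,2}}$. Then $[R^\sigma]\le C(\Lambda\sqrt\theta+r)$.
\end{itemize}
The constant $C$ does not depend on $D$.
\end{Lemma}

\begin{proof}
In case (a), \eqref{recursion} gives $R_i^\sigma=\sum_lH^l(G_i-G_0)^\top\mathbf e_l$. Lemma \ref{L:res} and \eqref{size} give $\|G_i\|_p\le C\sqrt p\,\|\tr Q_i\|_p^{1/2}\le Cp\sqrt\theta$, and the claim follows.

Now let $j_i=i$. The sums $\sum_{l<i}\hat\sigma_l\Delta_lB$ and $\sum_{l<i}\hat\sigma_l\Delta_l\tilde B$ are martingales for $(\Fc_{\tau_i})$ and $(\Gc_i)$ respectively. Since $\E\tau_N\le T+1$, they contribute at most $Cr$. The remaining part is treated one matrix entry at a time. We may thus regard $B$ as scalar and $H_i=(H_i^l)_l$ and $G_i$ as vectors of $\R^D$. We have to estimate
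\[
\bar R_i=\sum_{j<i}H_j\cdot(G_{j+1}-G_j).
\]
Write $|z|_Q^2=z^\top Qz$. As in the Kalman filter, we subtract a regression on $G_i$. Define
\begin{equation}\label{K}
K_0=H_0,\qquad K_{i+1}=H_i+(Q_i')^{-1}Q_i(K_i-H_i),
\end{equation}
and $M_i=\bar R_i-K_i\cdot G_i+K_0\cdot G_0$. Then $K_{i+1}$ is $\Gc_i$-measurable and
\begin{align*}
M_{i+1}-M_i&=(K_i-H_i)\cdot G_i-(K_{i+1}-H_i)\cdot G_{i+1}\\
&=(K_i-H_i)\cdot Z_i+(K_{i+1}-H_i)\cdot\phi_i\,\Delta_i\tilde B .
\end{align*}
By Lemma \ref{L:res}, this increment is centered given $\Gc_i$, with conditional variance
\begin{equation}\label{var}
\begin{aligned}
\varsigma_i&=\big(|K_i-H_i|_{Q_i}^2-|K_{i+1}-H_i|_{Q_i'}^2\big)+\eps\big((K_{i+1}-H_i)\cdot\phi_i\big)^2\\
&=|K_i-H_i|_{Q_i}^2-|K_{i+1}-H_i|_{Q_{i+1}}^2 .
\end{aligned}
\end{equation}
Both terms in the first line are nonnegative. By Doob's inequality, $[M]^2\le4\,\E\sum_i\varsigma_i$. It remains to bound this sum and the terms $K_i\cdot G_i$.

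\medskip
{\bf Case (c).} It\^o's formula gives
\[
|\E[H_{i+1}-H_i\mid\Gc_i]|\le C\Lambda\eps,\qquad\E[|H_{i+1}-H_i|^2\mid\Gc_i]\le C\Lambda^2\eps .
\]
Let $\Phi_i=|K_i-H_i|_{Q_i}^2$. Expand $\Phi_{i+1}=|(K_{i+1}-H_i)-(H_{i+1}-H_i)|^2_{Q_{i+1}}$. By \eqref{var} and Young's inequality,
\[
\E[\Phi_{i+1}\mid\Gc_i]+\varsigma_i\le(1+\eps)\Phi_i+C\Lambda^2\eps\,\tr Q_{i+1}.
\]
Since $\Phi_0=0$, we obtain $\max_i\E\Phi_i+\E\sum_i\varsigma_i\le C\Lambda^2\theta$. Also
\[
\E(K_i\cdot G_i)^2=\E|K_i|_{Q_i}^2\le2\,\E\Phi_i+2\,\E|H_i|_{Q_i}^2\le C\Lambda^2\theta .
\]
This proves (c).

\medskip
{\bf Case (b).} All the $Q_i$ are diagonal. We use positive measures $\pi_i^l$ on $\{0,\dots,i\}$ to record when the variance $Q_i^{ll}$ was supplied. Put $\pi_0^l=Q_0^{ll}\dirac_0$. If $\phi_i=\mathbf e_l$, put
\[
\pi_i\out=\frac{\eps}{Q_i^{ll}+\xi_i}\,(\pi_i^l+\xi_i\dirac_i),\qquad\pi_{i+1}^l=\pi_i^l+\xi_i\dirac_i-\pi_i\out,
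\]
and leave the other measures unchanged. By induction and \eqref{K}, $\pi_i^l$ has mass $Q_i^{ll}$ and $K_i^l$ is the $\pi_i^l$-average of $j\mapsto H_j^l$. Let $\Sigma_i=\sum_l\int(H_j^l-K_i^l)^2\pi_i^l(dj)$. Then $\Sigma_0=0$ and, for all $z\in\R^D$,
\[
\sum_l\int(H_j^l-z^l)^2\,\pi_i^l(dj)=\Sigma_i+|K_i-z|_{Q_i}^2 .
\]
Use this identity with $z=H_i$ at steps $i$ and $i+1$, and subtract. If $\phi_i=\mathbf e_l$, we get from \eqref{var}
\[
\varsigma_i+\Sigma_i-\Sigma_{i+1}=\int(H_j^l-H_i^l)^2\,\pi_i\out(dj).
\]
The same identity with $z=H_N$ bounds $\Sigma_N$. Put $\pi_i=\sum_l\pi_i^l$. Since $|H_j^l-H_i^l|\le L\,\dd(u_j,u_i)$,
\[
\sum_{i<N}\varsigma_i\le L^2\Big(\sum_{i<N}\int\dd(u_j,u_i)^2\,\pi_i\out(dj)+\int\dd(u_j,T)^2\,\pi_N(dj)\Big).
\]
The measures $\pi_i$ and $\pi_i\out$ have masses $\tr Q_i$ and $\eps$, and $\pi_{i+1}+\pi_i\out-\pi_i=\xi_i\dirac_i$. Lemma \ref{L:queue} in the Appendix therefore gives
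\begin{equation}\label{sumvar}
\E\sum_{i<N}\varsigma_i\le C\ell\theta .
\end{equation}
Finally $|K_i^l|\le L$, so $K_i\cdot G_i$ is conditionally Gaussian with variance at most $L^2\tr Q_i$. Hence $\|K_i\cdot G_i\|_p\le Cp\sqrt\theta$, which proves (b).
\end{proof}

\subsection{A stationary schedule}

Let $h\ge\eps$. Let $\Cc$ be the cone of positive semidefinite $D\times D$ matrices, whose dimension is $D_*=D(D+1)/2$. If all the $\phi_i$ are basis vectors, we may instead take for $\Cc$ the cone of nonnegative diagonal matrices, with $D_*=D$. Let $\gamma$ be the probability on $\Cc$ whose Lebesgue density is proportional to $e^{-\tr Q/h}$.

Let $\Ec=(Q_0,(S_j)_{j\ge1})$, where $Q_0$ has law $\gamma$ and $(S_j)$ is an independent Poisson process of rate $1/h$. Put $\tau_0=S_1$, $j_i=i$ and
\begin{equation}\label{rule}
y_i=\max\{y:Q_i-y\phi_i\phi_i^\top\in\Cc\},\qquad\tau_{i+1}=\min\{S_j:S_j\ge\tau_i,\ y_i+S_j-\tau_i>\eps\}.
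\end{equation}
Thus the model advances at once if the reservoir can afford the step. Otherwise the controller plays the current action of the model until the first Poisson time at which it can. With $F_i=Q_i-y_i\phi_i\phi_i^\top\in\Cc$ and $y_i'=y_i+\xi_i-\eps>0$, we have
\[
Q_{i+1}=F_i+y_i'\phi_i\phi_i^\top\ge\min(1,y_i'/y_i)\,Q_i .
\]
So all the $Q_i$ are positive definite, and \eqref{rule} defines a schedule.

\begin{Lemma}\label{L:stat}
Every $Q_i$ has law $\gamma$. The schedule has size $\theta=2D_*h$, provided that this number is at most $1/3$. Moreover $\E\max_i|R_i^b|^2\le Ch$, with $C$ independent of $D$.
\end{Lemma}

\begin{proof}
We condition on $(x_0,\tilde B)$ throughout. This makes $\phi_i$ and $b_i$ deterministic and, by Lemma \ref{L:res}, does not change the law of $\Ec$. We prove by induction that $Q_i$ has law $\gamma$ and is independent of $(y_l\wedge\eps)_{l<i}$.

Assume this for $i$. A line with direction $\phi_i\phi_i^\top$ that meets $\Cc$ does so in a half-line $\{F+y\phi_i\phi_i^\top:y\ge0\}$. Along it the density of $\gamma$ is proportional to $e^{-y/h}$. By Fubini's theorem, $y_i$ is exponential with mean $h$, and $y_i$, $F_i$, $(y_l\wedge\eps)_{l<i}$ are independent.

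On $\{y_i>\eps\}$ we have $y_i'=y_i-\eps$. On $\{y_i\le\eps\}$, $y_i'$ is the time from $\tau_i+\eps-y_i$ to the next Poisson point. In that case it is exponential with mean $h$ given $\mathcal P_i$, the $\sigma$-algebra generated by $Q_0$ and the Poisson process up to $\tau_i$. By lack of memory, in both cases $y_i'$ is exponential with mean $h$ given $F_i$ and $(y_l\wedge\eps)_{l\le i}$. Hence $(F_i,y_i')$ has the law of $(F_i,y_i)$ and is independent of $(y_l\wedge\eps)_{l\le i}$. This completes the induction. It also shows that the variables $y_i\wedge\eps$ are independent.

By homogeneity of the cone, $\tr Q_i/h$ has the Gamma law with shape $D_*$. Hence $\|\tr Q_i\|_p\le(D_*+p-1)h\le pD_*h$. Since $\|\tau_0\|_p\le ph$, we obtain \eqref{size}.

For the drift, write
\[
\xi_i-\eps=y_i'-y_i=1_{\{y_i\le\eps\}}(y_i'-h)+\big(h1_{\{y_i\le\eps\}}-y_i\wedge\eps\big).
\]
The first terms are martingale differences for $(\mathcal P_i)$, with variance $h^2\P(y_i\le\eps)\le h\eps$. The second terms are almost surely functions of $y_i\wedge\eps$, so they are independent. They are centered because $\E[y_i\wedge\eps]=h\,\P(y_i\le\eps)$, and their variance is at most $4h\eps$. Since $R_i^b=\sum_{l<i}(\xi_l-\eps)b_l$ and $|b_l|\le L$, Doob's inequality gives the last assertion.
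\end{proof}

\subsection{Construction of the intensity and conclusion}

Let $0<\delta\le1$, and use the schedule \eqref{rule} with
\begin{equation}\label{h}
h=\frac1{c_0n\delta^k}.
\end{equation}
Define targets by $a_j^*=\alpha_i$ if $\tau_i\le S_j<\tau_{i+1}$, and $a_j^*=a_0$ if $S_j\ge\tau_N$. As in the Appendix of \cite{BCFP}, use new independent uniform variables to draw $\eta_j$ from $\lambda$ conditioned on $\mathbf B(a_j^*,\delta)$. We add these variables to $\Fc_0$. Let $I$ be the step process of $(S_j,\eta_j)$ started at $a_0$, and let $X$ be the corresponding state. Each $\tau_i$ is a Poisson time, so $\rho(I_t,\alpha_i)\le\delta$ on $[\tau_i,\tau_{i+1})$.

\begin{Lemma}\label{L:adm}
We have $\E\,g(X)\le Y_0^n$.
\end{Lemma}

\begin{proof}
To find $a_j^*$, one runs \eqref{rule} and the $W$-coordinates of \eqref{recursion} until the first step that cannot be completed with the points $S_1,\dots,S_j$. Hence, for Borel maps $\mathsf T_j$,
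\[
a_j^*=\mathsf T_j(\Theta,Q_0;S_1,\dots,S_j,W_{\cdot\wedge S_j}).
\]
Fix a value $\vartheta$ of $(\Theta,Q_0)$. On the space of Section \ref{S:rand} define, for $t\in(S_{j-1},S_j]$,
\[
a^*(t)=\mathsf T_j(\vartheta;S_1,\dots,S_{j-1},t,W_{\cdot\wedge t}),\qquad\nu_t(a)=\frac{1_{\mathbf B(a^*(t),\delta)}(a)}{h\,\lambda(\mathbf B(a^*(t),\delta))}.
\]
This field is $\F^{W,\mu}$-predictable and satisfies $\int_A\nu_t\,d\lambda=1/h$. By {\bf (A2)}-(ii) and \eqref{h}, $0\le\nu\le n$.

In our construction, $(x_0,B)$ is independent of $(\Theta,Q_0)$. Given $(x_0,B)$ and $(\Theta,Q_0)=\vartheta$, the law of the marked points in $[0,T]$ is $e^{-T/h}\prod_j\nu_{s_j}(a_j)\,ds_j\,\lambda(da_j)$ on the ordered finite sequences. For the Poisson measure of Section \ref{S:rand} this law is $e^{-\lambda(A)T}\prod_jds_j\,\lambda(da_j)$. The ratio is $\kappa_T^\nu$. On both spaces $X$ is the limit in probability of the same Picard iterates, which are functionals of $(x_0,B,I)$. Therefore $\E[g(X)\mid(\Theta,Q_0)=\vartheta]$ equals $\E[\kappa_T^\nu g(X)]$, computed on the space of Section \ref{S:rand}.

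For $0<z\le1$ we have $\nu\vee z\in\Vc_n$. As $z\to0$, $\kappa_T^{\nu\vee z}$ tends to $\kappa_T^\nu$ and is dominated by the square integrable variable $e^{\lambda(A)T}n^{\mu((0,T]\times A)}$. So $\E[\kappa_T^\nu g(X)]\le Y_0^n$ by \eqref{known}. It remains to integrate over $\vartheta$.
\end{proof}

Here $j_i=i$, so $w=0$ in Proposition \ref{P:comp}. Combining that proposition with Lemmas \ref{L:stat} and \ref{L:adm}, we get
\begin{equation}\label{final}
\tilde J(\mathsf a)-Y_0^n\le C\big(\ell\sqrt\theta+\delta+[R^\sigma]\big),\qquad\theta=\frac{2D_*}{c_0n\delta^k},
\end{equation}
whenever $\eps\le h$ and $\theta\le1/3$. By \eqref{reduction}, it remains to choose $\phi_i$ and $\delta$ and to bound the right side. From here on, constants may depend on all the data, and $\ell\le C\ell(n)$. In each case below $\theta\le1/3$ for large $n$. The finitely many other $n$ are absorbed in the constant.

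We use the following normalization. If a vector $\varphi$ satisfies $|\varphi|\le z$, then $(\varphi/z,(1-|\varphi|^2/z^2)^{1/2})$ is a unit vector of which $\varphi$ is a linear function.

\medskip
\noindent{\bf Proof of (i).} Take $\delta=n^{-1/(k+2)}$, so that $\theta=2D_*\delta^2/c_0$. Under {\bf (A3)}-(a), $\sigma_i$ is a function of $\tilde W|_{[0,u_i]}$, and we let $\phi_i$ be the normalization of the vector of its entries. Under (b), we let $\phi_i=\mathbf e_l$ when $\alpha_i$ lies in the $l$-th piece, choose $a^l$ in that piece, and use the diagonal cone. Under (c), we let $\phi_i$ be the normalization of $(\varphi^l(\alpha_i))_l$. In each case $D$ does not depend on $n$ and \eqref{factor} holds with $r=0$. The corresponding part of Lemma \ref{L:noise} bounds \eqref{final} by $C\ell(n)\delta$.

\medskip
\noindent{\bf Proof of (ii).} Keep the same $\delta$ and fix an integer $s>k'$. Cover $A$ by disjoint cubes of side $\delta^{1/s}$. On each cube, replace $\Gamma$ by its Taylor polynomial in $a$ of degree $s-1$ at the center. This gives a sum as in {\bf (A3)}-(c), in which each $\varphi^l$ is a monomial times the indicator of a cube. At each point only the monomials of one cube are nonzero, so $|\varphi|\le C_s$. After normalization we have \eqref{factor} with
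\[
r\le C_s\delta,\qquad D\le C_s\delta^{-k'/s},\qquad\Lambda^2\le C_sD,\qquad\theta\le CD^2\delta^2 .
\]
By Lemma \ref{L:noise}-(c), \eqref{final} is at most $C_sD^{3/2}\delta\le C_s\delta^{1-3k'/(2s)}$. We conclude by taking $s$ large.

\medskip
\noindent{\bf Proof of (iii).} Take $\delta=n^{-1/(2k+2)}$, and let $a^1,\dots,a^D$ be a maximal $\delta$-separated set in $A$. The balls $\mathbf B(a^l,\delta/2)$ are disjoint, so $D\le C\delta^{-k}$ by {\bf (A2)}-(ii). Put $\phi_i=\mathbf e_l$ for the first $l$ such that $\rho(\alpha_i,a^l)\le\delta$, and use the diagonal cone. Then $\theta\le C/(n\delta^{2k})=C\delta^2$, and Lemma \ref{L:noise}-(b) applies with $r=L\delta$. So \eqref{final} is at most $C\ell(n)\delta$. \qed

\section{Proof of Theorem \ref{Grid}}\label{S:grid}

Clearly $\upsilon_0^h\le\upsilon_0$. We may assume that $h$ is small and that $\eps\le h$. We shall construct a schedule with $\Ec$ trivial, $\tau_0=0$ and $\xi_i\in\{0,h\}$. Put $I_t=\alpha_{j_i}$ on $[\tau_i,\tau_{i+1})$ and $I_t=a_0$ for $t\ge\tau_N$. By \eqref{observable}, $I$ belongs to $\Ac_h^W$ for each fixed value of $\Theta$. Hence $\E\,g(X)\le\upsilon_0^h$. By \eqref{reduction} and Proposition \ref{P:comp} with $\delta=0$, it suffices to obtain a size $\theta$ equal to a constant times $h$, together with $[R]+w\le C\ell\sqrt h$.

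\medskip
\noindent{\bf Case I: full observation.} Let $\phi_i$ be the normalization of the vector of entries of $\sigma_i$. Define
\[
\chi_j=(1,u_j,\tilde X_{u_j},|\tilde X_{u_j}|^2),\qquad\bar\chi_j=(\chi_j,b_j,\phi_j\phi_j^\top)\in\R^{D_\circ}.
\]
The dimensions $D$ and $D_\circ$ depend only on $q$ and $d$, and $\bar\chi_j$ is a function of $\tilde W|_{[0,u_j]}$. We keep a positive measure $\pi_i$ on the past steps of the model. It represents the actions that the true controller still owes. Start from $\pi_0=0$ and, at step $i$, consider $\pi_i+\eps\dirac_i$.
\begin{itemize}
\item If its mass is less than $D_\circ h$, put $\xi_i=0$, $j_i=i$ and $\pi_{i+1}=\pi_i+\eps\dirac_i$.
\item Otherwise, by Carath\'eodory's theorem for cones, there is a positive measure $\pi'$ on $\{0,\dots,i\}$ with at most $D_\circ$ atoms which gives the same integral to $\bar\chi$. It has the same mass, so it has an atom of weight at least $h$. Let $j_i$ be the first such atom, and put $\xi_i=h$ and $\pi_{i+1}=\pi'-h\dirac_{j_i}$.
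\end{itemize}
To choose $\pi'$ in a Borel way, take the first set of indices, in a fixed order, whose vectors $\bar\chi_j$ are linearly independent and generate a cone containing the integral.

Since $\eps\le h$, the mass of every $\pi_i$ is less than $D_\circ h$. By construction,
\begin{equation}\label{debt}
\sum_{l<i}(\xi_l\bar\chi_{j_l}-\eps\bar\chi_l)=-\int\bar\chi_j\,\pi_i(dj).
\end{equation}
Take $Q_0=D_\circ h\,\mathrm{Id}$. Then $Q_i=Q_0-\int\phi_j\phi_j^\top\pi_i(dj)$ is positive definite, and we have a schedule of size $\theta=DD_\circ h$. By \eqref{debt}, $|R_i^b|\le LD_\circ h$ and $\tau_N\le T$. Lemma \ref{L:noise}-(a) gives $[R^\sigma]\le C\ell\sqrt h$. Finally, Lemma \ref{L:queue} with $\pi_i\out=\xi_i\dirac_{j_i}$ gives $w^2\le C\ell h$.

\medskip
\noindent{\bf Case II: $A=\{a^1,\dots,a^D\}$.} Take $Q_0=h\,\mathrm{Id}$ and $j_i=i$, so that $w=0$. If $\alpha_i=a^l$, put $\phi_i=\mathbf e_l$ and $\xi_i=h1_{\{Q_i^{ll}\le\eps\}}$. The diagonal entries of $Q_i$ stay in $(0,h]$, so the schedule has size $\theta=Dh$. Lemma \ref{L:noise}-(b) bounds $[R^\sigma]$.

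For the drift, let $H_i^l$ be a fixed coordinate of $b_{u_i}(\tilde X,a^l)$, and define $K_i$ and $\varsigma_i$ by \eqref{K} and \eqref{var}. The proof of \eqref{sumvar} applies unchanged. By \eqref{K}, the same coordinate of $R_i^b$ equals
\[
\sum_l(Q_i^{ll}K_i^l-Q_0^{ll}K_0^l)+\eps\sum_{j<i}(K_{j+1}-H_j)\cdot\phi_j .
\]
By the first line of \eqref{var}, its absolute value is at most $2L\theta+(T\sum_j\varsigma_j)^{1/2}$. Hence $[R^b]\le C\ell\sqrt h$. \qed

\begin{Remark}
The law of $x_0$ was used only in the last line of the proof of Proposition \ref{P:comp}. If $g$ is globally Lipschitz, the constant in Theorem \ref{Grid} is therefore independent of the starting point, as it is in \cite{JPR}.
\end{Remark}

\section{Optimality and numerical implications}\label{S:opt}

\subsection{Proof of Proposition \ref{Lower}}

We take $T=1$, $m=0$ and $x_0=0$.

\medskip
\noindent{\bf Case I: $k\ge1$.} Let $A=[0,1]^k$, let $\lambda$ be Lebesgue measure, and let $X=W$ in $\R^k$. Let $\Pi:\R^k\to A$ replace each coordinate by its distance to $2\mathbb Z$. Take $g=0$ and $f_t(x,a)=-|a-\Pi(x(t))|$. The control $\alpha_t=\Pi(W_t)$ shows that $\upsilon_0=0$.

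Put $p_s(z,a)=\P(|a-\Pi(z+W_s)|\le\delta)$. For $0<s\le1$, the first coordinate of $\Pi(z+W_s)$ has a density bounded by a constant times $s^{-1/2}$. Thus
\begin{equation}\label{anti}
p_s(z,a)\le C_1\delta/\sqrt s,\qquad\int_Ap_s(z,a)\,da\le(2\delta)^k,
\end{equation}
where the second bound follows from Fubini's theorem.

Let $\nu\in\Vc_n$ and $0<s\le1/2\le t\le1$. Either $I_t=I_{t-s}$, or $I_t$ is the mark of a point of $\mu$ in $(t-s,t]$. Under $\P^\nu$, $W$ is an $\F^{W,\mu}$-Wiener process. Conditioning at time $t-s$ and at the jump times, and then using the compensator of $\mu$ and \eqref{anti}, we obtain
\begin{align*}
\P^\nu(|I_t-\Pi(W_t)|\le\delta)&\le\E^\nu p_s(W_{t-s},I_{t-s})+\E^\nu\int_{(t-s,t]\times A}p_{t-r}(W_r,a)\,\mu(dr\,da)\\
&\le C_1\delta/\sqrt s+ns(2\delta)^k .
\end{align*}
Choose $s=16C_1^2\delta^2$ and $\delta=c\,n^{-1/(k+2)}$. For small $c$ we have $s\le1/2$ and the right side is at most $1/2$. Hence $J^\Rc(\nu)\le-\delta/4$ for every $\nu\in\Vc_n$.

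Now let $\alpha\in\Ac_h^W$, and let $t$ lie in the second half of a grid interval. By \eqref{anti}, $\P(|\alpha_t-\Pi(W_t)|\le c\sqrt h)\le1/2$ for small $c$. Such times fill at least a quarter of $[0,1]$, so $J(\alpha)\le-c\sqrt h/8$.

\medskip
\noindent{\bf Case II: $k=0$.} Let $A=\{0,1\}$ with counting measure, $a_0=1$, $dX_t=\alpha_t\,dW_t$, $f=0$ and $g(x)=-|x(1)|$. Again $\upsilon_0=0$. Under $\P^\nu$ the process $X$ is a martingale that equals $W$ up to $S_1$. For $s=1/(8n)$ we have $\P^\nu(S_1\le s)\le2ns=1/4$. Therefore
\[
\E^\nu|X_1|\ge\E^\nu|X_s|\ge\E^\nu|W_s|-\E^\nu\big[|W_s|1_{\{S_1\le s\}}\big]\ge\big(\sqrt{2/\pi}-1/2\big)\sqrt s ,
\]
which is a positive multiple of $n^{-1/2}$. \qed

\subsection{Numerical implications}

Under {\bf (A3)}, in the Markovian case, the penalized BSDE has accuracy $\delta$ as soon as $n$ is of order $\delta^{-(k+2)}$. By Proposition \ref{Lower}, no smaller order is sufficient in general. The dimension of the action space thus has an unavoidable cost in the penalization parameter.

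For a time grid under full observation the exponent does not depend on $A$. Consider a Markovian fully observed problem with Lipschitz $g$, let $T/h$ be an integer, and define $\bar v(T,\cdot)=g$ and
\[
\bar v(t,z)=\sup_{a\in A}\Big\{hf_t(z,a)+\E\,\bar v\big(t+h,z+hb_t(z,a)+\sigma_t(z,a)W_h\big)\Big\}.
\]
Then $\bar v(0,x_0)$ is the value of the controlled Euler scheme. The strong error of that scheme is $O(\sqrt h)$ uniformly over $\Ac_h^W$. Theorem \ref{Grid} therefore gives $|\upsilon_0-\bar v(0,x_0)|\le C\sqrt h$.

\appendix
\section{Appendix}

We prove the estimate on waiting times used in Lemma \ref{L:noise} and in Section \ref{S:grid}. We keep the notation of Section \ref{S:proof}, for a schedule of size $\theta$. Let $\chi_j=(1,u_j,\tilde X_{u_j},|\tilde X_{u_j}|^2)$, and write $|\pi|$ for the mass of a measure $\pi$.

\begin{Lemma}\label{L:queue}
Let $\pi_0$ be a $\Gc_0$-measurable positive measure on $\{0\}$. For $0\le i<N$, let $\pi_{i+1}$ and $\pi_i\out$ be $\Gc_i$-measurable positive measures on $\{0,\dots,i\}$. Suppose that $\int\chi\,d(\pi_{i+1}+\pi_i\out-\pi_i)$ is a multiple of $\chi_i$, that $\big\||\pi_i|\big\|_2\le2\theta$ for all $i$, and that $\sum_i|\pi_i\out|\le T$. Then
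\[
\E\Big[\sum_{i<N}\int\dd(u_j,u_i)^2\,\pi_i\out(dj)+\int\dd(u_j,T)^2\,\pi_N(dj)\Big]\le C\ell\theta .
\]
\end{Lemma}

\begin{proof}
{\bf Markovian case.} Put
\[
\Psi_i=\int\dd(u_j,u_i)^2\pi_i(dj),\qquad c_i=\int\dd(u_j,u_i)^2\pi_i\out(dj).
\]
For fixed $i$ and $j\le i$, the quantity $\dd(u_j,u_i)^2$ is a linear function of $\chi_j$ that vanishes at $j=i$. Hence $\int\dd(u_j,u_i)^2\pi_{i+1}(dj)=\Psi_i-c_i$. Since $b_i$ and $\sigma_i$ are bounded, Lemma \ref{L:res} gives
\[
\E[\dd(u_j,u_{i+1})^2\mid\Gc_i]\le(1+\eps)\,\dd(u_j,u_i)^2+C\eps,\qquad j\le i .
\]
Integrating against $\pi_{i+1}$, we get $\E\Psi_{i+1}+\E c_i\le(1+\eps)\E\Psi_i+C\eps\theta$. As $\Psi_0=0$, the discrete Gronwall lemma yields $\E\Psi_N+\sum_i\E c_i\le C\theta$.

\medskip
{\bf Path-dependent case.} Apply the balance condition to the function $u_i-u_j$, which is also linear in $\chi_j$, and sum over $i$. This gives Little's formula
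\[
\sum_{i<N}\int(u_i-u_j)\,\pi_i\out(dj)+\int(T-u_j)\,\pi_N(dj)=\eps\sum_{i<N}|\pi_{i+1}| .
\]
Let $\Xi=\sup_{s\le t\le T}\dd(s,t)^2/(t-s+\theta)$. The random variable in the statement is at most
\[
\Xi\,\Big(\eps\sum_{i<N}|\pi_{i+1}|+\theta T+\theta|\pi_N|\Big).
\]
By the Cauchy--Schwarz inequality, it suffices to prove that $\|\Xi\|_2\le C\log(1/\theta)$.

Given $s\le t$, let $l\ge0$ be the least integer with $2^l\theta\ge t-s$. Then $2^l\theta\le2(t-s+\theta)$, and $[s,t]$ lies in an interval $[j2^l\theta,(j+2)2^l\theta]\cap[0,T]$ with $j$ an integer. At most $C/\theta$ such intervals occur. By \eqref{bdg}, the squared $\dd$-distance between the endpoints of such an interval, divided by $2^l\theta$, has $L^p$ norm at most $Cp$. The bound on $\Xi$ now follows from \eqref{max}.
\end{proof}

\end{document}
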